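\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Scri}{\mathscr{I}^+}
\newcommand{\Hor}{\mathcal{H}^+}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NP}{\mathcal{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\pp}{\partial_{\tilde\phi}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Price's law for all modes in Kerr]{Price's law for all modes of Maxwell and Teukolsky fields in subextremal Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

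\begin{document}

\begin{abstract}
We determine the late-time tail of every spherical mode of a solution to the Teukolsky equation, for every spin $s\in\frac12\mathbb{Z}$ and every Kerr black hole with $|a|<M$. Up to an error smaller than any prescribed power of time, the solution is a finite sum of Laplace integrals. This gives asymptotic expansions to all orders. For data in a single mode $\ell'$, it gives the leading term of each mode $\ell$, uniformly from the event horizon to null infinity. The exponents are sharp, and for compactly supported data they confirm the mode coupling laws predicted by Barack--Ori, Hod and Harms--Bernuzzi--Br\"ugmann. Data with non-vanishing Newman--Penrose constants are covered as well. For all components of a Maxwell field we obtain the Kerr counterpart, without loss, of the almost Price's law proved by Ma on Schwarzschild.
\end{abstract}

\maketitle

\section{Introduction}

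The subject of this paper is the late-time tail of a Maxwell field, that is, of a real two-form $\mathbf F$ with
\[
\di\mathbf F=0,\qquad \di\,{}^\star\mathbf F=0,
\]
outside a Kerr black hole. Ma \cite{Ma} proved almost sharp decay for fields supported on high spherical modes of a Schwarzschild background, and a slower, mode-independent rate on slowly rotating Kerr. Rotation couples the modes and changes their rates. We find these rates, together with the leading terms, in the full subextremal range. The argument works for any spin, and we give it in that generality.

\subsection{Hyperboloidal foliation of Kerr spacetimes}
Fix $|a|<M$, let $(t,r,\theta,\phi)$ be Boyer--Lindquist coordinates, and put
\[
\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\quad \rho=r-M,\quad \kappa=r-ia\cos\theta,\quad \Sigma=|\kappa|^2,
\]
with $r_+>r_-$. Define $r^*$ by $\di r^*=(r^2+a^2)\Delta^{-1}\di r$ and $r^*-\rho-2M\log\rho\to0$ at infinity. The ingoing coordinates are $(v,r,\theta,\tilde\phi)$, where $v=t+r^*$ and $\tilde\phi=\phi-\int_r^\infty a\Delta^{-1}\di r$.

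Fix $h\in C^\infty([r_+,\infty))$ such that $h-2r^*$ is a smooth function of $1/r$ near infinity and
\begin{equation}\label{eq:b}
b:=\Delta h'^2-2(r^2+a^2)h'\quad\text{satisfies}\quad \sup\,(b+a^2)<0 .
\end{equation}
Set $\tau=v-h(r)$. Its level sets are spacelike, cross the event horizon $\Hor$, and end at null infinity $\Scri$. Every compact piece of a spacelike hypersurface of the form $v=h(r)$, for example of a Boyer--Lindquist slice, belongs to such a foliation.

\subsection{Maxwell equations and the Teukolsky equation}
We normalize the components as in \cite{Ma}. With the Kinnersley tetrad $(l,n,\mathbf m,\bar{\mathbf m})$, let
\[
\psi_{+1}=\tfrac{\Delta}{\sqrt2}\mathbf F(l,\mathbf m),\quad
\psi_0=\kappa^2\big(\mathbf F(l,n)+\mathbf F(\bar{\mathbf m},\mathbf m)\big),\quad
\psi_{-1}=\tfrac{\sqrt2\kappa^2}{\Delta}\mathbf F(\bar{\mathbf m},n).
\]
The components in a tetrad regular on $\Hor$ are $\widetilde\Upsilon_{+1}=\psi_{+1}/(\sqrt2\Sigma)$, $\widetilde\Upsilon_0=\kappa^{-2}\psi_0$ and $\widetilde\Upsilon_{-1}=\sqrt2\Sigma\kappa^{-2}\psi_{-1}$. In ingoing coordinates put
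\[
Y=-\pa_r,\quad \hat V=\pa_r+\tfrac{2}{\Delta}\big((r^2+a^2)\pa_v+a\pp\big),\quad
\mathcal L_n^\pm=\pa_\theta+n\cot\theta\pm i\big(\tfrac{1}{\sin\theta}\pp+a\sin\theta\,\pa_v\big).
\]
The Maxwell equations then read
\begin{equation}\label{eq:Maxwell}
\begin{aligned}
\mathcal L_0^+\psi_0&=2\kappa^2Y(\kappa^{-1}\psi_{+1}),&\quad \mathcal L_0^-\psi_0&=2\kappa^2\hat V(\kappa^{-1}\Delta\psi_{-1}),\\
\Delta\hat V\psi_0&=2\kappa^2\mathcal L_1^-(\kappa^{-1}\psi_{+1}),& Y\psi_0&=2\kappa^2\mathcal L_1^+(\kappa^{-1}\psi_{-1}).
\end{aligned}
\end{equation}
The scalars $\psi_{\pm1}$ solve the Teukolsky equation $\T\psi=0$ \cite{Teu} with $s=\pm1$. For a scalar of spin weight $s\in\frac12\mathbb Z$,
\begin{equation}\label{eq:T}
\begin{aligned}
\T&=\Delta\pa_r^2+2\big[(1-s)\rho+(r^2+a^2)\pa_v+a\pp\big]\pa_r+2\big[(1-2s)r+a\pp\big]\pa_v+A(\pa_v),\\
A(z)&=\mathbf S+a^2z^2\sin^2\theta-2iasz\cos\theta,\\
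\mathbf S&=\tfrac1{\sin\theta}\pa_\theta\sin\theta\,\pa_\theta+\tfrac1{\sin^2\theta}\big(\pp^2+2is\cos\theta\,\pp\big)-s^2\cot^2\theta-s .
\end{aligned}
\end{equation}
In the coordinates $(\tau,r,\theta,\tilde\phi)$ we write $\T=P(\pa_\tau)$, with $P(z)=P_0+zP_1+z^2P_2$.

\begin{definition}
Let $\E^k$ be the space of spin weight $s$ scalars $\varphi$ such that $r\varphi$ is $C^k$ on $[0,1/r_+]_{1/r}\times\mathbb S^2$, and let $\E=\bigcap_k\E^k$. A solution $\psi$ is \emph{regular} if its data $(\varphi_0,\varphi_1)=(\psi,\pa_\tau\psi)|_{\tau=0}$ lie in $\E$. We write $\|\psi\|_k(\tau)$ for the supremum, on a level set of $\tau$, of the derivatives of $r\psi$ of order at most $k$ in $\tau$, $1/r$ and the angles.

All such data are of \emph{class} $\iota=0$. They are of \emph{class} $\iota=1$ if they vanish for large $r$; their support may meet $\Hor$.
\end{definition}

\subsection{Modes and two functionals of the data}
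Let $Y_{\ell m}$, $\ell\ge\max(|m|,|s|)$, be the orthonormal spin-weighted spherical harmonics, so that $\mathbf SY_{\ell m}=-(\ell+s)(\ell-s+1)Y_{\ell m}$. We denote the coefficients of $\psi$ by $\psi_{\ell m}$. For small $z\in\mathbb C$, the harmonic $Y_{jm}$ continues holomorphically to a spheroidal harmonic
\[
S_{jm}(z)=\sum_\ell c_{j\ell}(z)Y_{\ell m},\qquad A(z)S_{jm}=-\lambda_{jm}(z)S_{jm},\qquad \sum_\ell c_{j\ell}^2=1 .
\]
For $\ell\ge j$ let $\gamma_{j\ell}=\lim_{z\to0}z^{j-\ell}c_{j\ell}(z)$; this is computed in Lemma \ref{lem:ang}. A function $e^{zv}R(r)S_{jm}(z)$ solves $\T\psi=0$ precisely when $L(z)R=0$, where
\begin{equation}\label{eq:L}
L(z)=\Delta\pa_r^2+2\big[(1-s)\rho+(r^2+a^2)z+iam\big]\pa_r+2\big[(1-2s)r+iam\big]z-\lambda_{jm}(z).
\end{equation}
Let $R_{jm}(r,z)$ be the solution, smooth at $r_+$ and holomorphic in $z$, given by Lemma \ref{lem:hor}. At $z=0$ it is a monic polynomial $p_{jm}(r)$ of degree $j+s$.

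\begin{definition}\label{def:func}
Let $w_0=\Delta^{-s}\exp(-2im\int_r^\infty a\Delta^{-1}\di r)$.
\begin{enumerate}
\item For a radial function $g\in\E$, let $\NP_{jm}[g]$ be the coefficient of $\rho^{-1}$ in the expansion of $w_0p_{jm}g$ at infinity.
\item For $g\in C_c^\infty([r_+,\infty))$, let $\mathcal I_{jm}[g]=\int_{r_+}^\infty w_0p_{jm}g\,\di r$. If $g$ does not vanish near $r_+$, the integral is understood as in \eqref{eq:I}.
\end{enumerate}
Put $\mathcal M_{jm}=\NP_{jm}/(2M)$ in class $0$ and $\mathcal M_{jm}=\mathcal I_{jm}$ in class $1$. The \emph{source} of a solution and its spheroidal components are
\begin{equation}\label{eq:source}
f(z)=P_2\varphi_1+(P_1+zP_2)\varphi_0,\qquad g_{jm}(z)=\sum_\ell c_{j\ell}(z)f_{\ell m}(z).
\end{equation}
The numbers $\NP_{jm}[g_{jm}(0)]$ are the \emph{Newman--Penrose constants} of the solution.
\end{definition}

\subsection{Main theorems}
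The first theorem describes the tail to all orders.

\begin{thm}\label{thm:tail}\textbf{(Tail formula).}
Let $|a|<M$, $s\in\frac12\mathbb Z$ and $k\in\mathbb N$, and let $\psi$ be a regular solution of class $\iota$. For every sufficiently large $J$ there is $\veps>0$ such that, as $\tau\to\infty$,
\begin{equation}\label{eq:tail}
\Big\|\psi-\sum_{j\le J}\sum_{|m|\le j}\int_0^\veps e^{-\eta v}D_{jm}(\eta)\,\A_{jm}(-\eta)\,R_{jm}(r,-\eta)\,S_{jm}(-\eta)\,\di\eta\Big\|_k=O(\tau^{-k}).
\end{equation}
The factors $D_{jm}$ and $\A_{jm}$ have the following properties.
\begin{enumerate}
\item $D_{jm}$ is independent of $\psi$. The function $\eta^{-2j-2}D_{jm}$ is a convergent power series in $\eta$ and $\eta\log\eta$, and
\begin{equation}\label{eq:D}
D_{jm}(\eta)=(-1)^{j-s}M\frac{(j-s)!\,(j+s)!}{((2j+1)!)^2}(2\eta)^{2j+2}\big(1+O(\eta\log\eta)\big).
\end{equation}
\item $z\A_{jm}(z)$ is holomorphic near $0$. If $g_{jm}(z)=z^ng^*+O(z^{n+1})$, then
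\begin{equation}\label{eq:amp}
\A_{jm}(z)=z^{n+\iota-1}\big(\mathcal M_{jm}[g^*]+O(z)\big).
\end{equation}
\end{enumerate}
In particular, $\psi$ at each fixed $r\ge r_+$, and $r\psi$ on $\Scri$, have complete asymptotic expansions in the functions $\tau^{-n}(\log\tau)^i$, with integers $0\le i\le n$.
\end{thm}

Suppose now that the data are radial multiples of one harmonic $Y_{\ell'm}$. Let $\ell_0=\max(|m|,|s|)$, increased by $1$ if $s=0$ and $\ell'-m$ is odd. We distinguish three types of data and attach a number $\ell_*$ to each:
\begin{equation}\label{eq:lstar}
\ell_*=\begin{cases}
\max(\ell'-2,\ell_0)&\text{for general data},\\
\max(\ell'-1,\ell_0)&\text{for data with }\varphi_1=0,\\
\max(\ell'-2,\ell_0)&\text{for data with }\varphi_0=0,\text{ except that }\ell_*=\ell'\text{ if }m=0,\ \ell'=\ell_0+1.
\end{cases}
\end{equation}
Put $n_j=\max(\ell_*-j,0)$. Lemma \ref{lem:coupling} shows that $g_{jm}=z^{n_j}g_j^*+O(z^{n_j+1})$ and computes $g_j^*$ from the data. We set
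\[
Q_j=\mathcal M_{jm}[g_j^*],\qquad C_j=(-1)^{j-s+1}2^{2j+2}M\frac{(j-s)!\,(j+s)!}{(2j+1)!}.
\]

\begin{thm}\label{thm:price}\textbf{(Price's law for all modes in Kerr).}
Let $0<|a|<M$ and $s\in\frac12\mathbb Z$. Let $\psi$ arise from data of class $\iota$ in the mode $(\ell',m)$, of one of the three types. Let $\ell\ge\ell_0$, with $\ell-\ell'$ even if $s=0$. Then for large $\tau$, uniformly in $r\ge r_+$,
\begin{equation}\label{eq:price}
\Big|\psi_{\ell m}-\sum_{j\le\ell}C_j\gamma_{j\ell}Q_j\,p_{jm}(r)\,\pa_\tau^{\ell-j+n_j+\iota}\Big(\frac1{\tau^{j+1-s}v^{j+1+s}}\Big)\Big|\lesssim\frac{\log\tau}{\tau}\,\mathfrak B,
\end{equation}
and $|\psi_{\ell m}|\lesssim\mathfrak B$, where
\[
\mathfrak B=(r/v)^{\min(\ell,\ell_*)+s}\,v^{-1}\,\tau^{-\max(\ell,\ell_*)-1-\iota+s}.
\]
The following limits as $\tau\to\infty$ exist, and each is a non-zero linear functional on the data of the given class and type:
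\begin{enumerate}
\item $\tau^{\ell+\ell_*+2+\iota}\,\psi_{\ell m}$ at fixed $r>r_+$, with finitely many values of $r$ excepted;
\item $\tau^{\ell+\ell_*+2+\iota+\zeta}\,\psi_{\ell m}$ on $\Hor$, where $\zeta=1$ if $m=0$ and $s>0$, and $\zeta=0$ otherwise;
\item $\tau^{\max(\ell,\ell_*)+1+\iota-s}\,r\psi_{\ell m}$ on $\Scri$.
\end{enumerate}
With the first value of $\ell_*$ in \eqref{eq:lstar}, estimate \eqref{eq:price} also holds for data supported on all the modes $(\ell'',m)$ with $\ell''\ge\ell'$ (and $\ell''-\ell'$ even if $s=0$).
\end{thm}

\begin{remark}
Take $\iota=1$ and $s\ne0$. For $\varphi_0=0$ the exponents are those collected in \cite[(37)--(39)]{CRT}. When $\ell'=\ell_0+1$, the value of Hod \cite{Hod} is the right one for $m\neq0$, and the correction of \cite{HBB} is the right one for $m=0$. For $\varphi_1=0$ we obtain the empirical laws \cite[(41)--(42)]{CRT} and their extension to all $m$. For $s=0$ and general data we obtain the laws of \cite{ZKB} and \cite[Section 1.3]{AAGKerr}; the modes with $\ell-\ell'$ odd then vanish by symmetry.
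\end{remark}

\begin{thm}\label{thm:Maxwell}\textbf{(Decay for the full Maxwell field).}
Let $|a|<M$. Let $\mathbf F$ be a Maxwell field, smooth up to $\Hor$, such that $\psi_{\pm1}$ are regular solutions with data of class $\iota$ supported on the modes $\ell\ge\ell'$. Put $\ell_*=\ell'$ if $a=0$ and $\ell_*=\max(\ell'-2,1)$ if $a\ne0$. Then, with $\mathbf q$ the complex charge of $\mathbf F$, for all $n\in\mathbb N$ and large $\tau$,
\begin{equation}\label{eq:Maxdecay}
|\pa_\tau^n\widetilde\Upsilon_{\pm1}|\lesssim v^{-2\mp1}\tau^{-\ell_*-1-\iota\pm1-n},\qquad
|\pa_\tau^n(\widetilde\Upsilon_0-\kappa^{-2}\mathbf q)|\lesssim v^{-2}\tau^{-\ell_*-1-\iota-n}.
\end{equation}
If $a=0$ and the Newman--Penrose constants of $\psi_{\pm1}$ with $j=\ell'$ vanish, then \eqref{eq:Maxdecay} holds with $\iota=1$.

If $a\ne0$, then for each $m$ and each class there is a Maxwell field for which every mode $(\ell,m)$ of $\psi_{\pm1}$ has exactly the rates (1) and (2) of Theorem \ref{thm:price}, with $\ell_*=\max(|m|,1)$.
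\end{thm}

\begin{remark}
For $a=0$, \eqref{eq:Maxdecay} gives the rates of \cite{Ma} without the factor $\tau^{\veps}$; that improvement is due to Ma--Zhang \cite{MZSchw}. Our results have three limitations. We assume smoothness at $\Scri$, whereas \cite{Ma} assumes finite weighted energies. We do not treat $|a|=M$. Finally, the lower bounds in Theorem \ref{thm:price} concern unconstrained Teukolsky data, and we do not claim that \eqref{eq:Maxdecay} is attained by Maxwell data for every $\ell'$.
\end{remark}

\subsection{Related results}
The law $\tau^{-2\ell-3}$ on Schwarzschild goes back to Price \cite{Price}. Its Kerr version was derived heuristically by Barack and Ori \cite{Barack,BO} and by Hod \cite{Hod}, and was tested and amended numerically in \cite{HBB,ZKB,CRT}.

Sharp upper bounds for scalar waves were proved by Tataru \cite{Tataru}, and the leading term was found by Angelopoulos--Aretakis--Gajic \cite{AAG18} and Hintz \cite{Hintz}. In spherical symmetry all modes are understood, by \cite{Hintz,AAGRN} for $s=0$ and by Ma--Zhang \cite{MZSchw} for $|s|=0,1,2$. The first logarithmic correction was obtained in \cite{AAGlog}.

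On Kerr, decay for $|s|=1,2$ in the full subextremal range is due to Shlapentokh-Rothman and Teixeira da Costa \cite{SRTdC}, and decay for the middle Maxwell component to Benomio and Teixeira da Costa \cite{BTdC}. The leading term of the whole Teukolsky field, which comes from the lowest mode, was computed by Ma--Zhang \cite{MZKerr} for small $|a|$ and by Millet \cite{Millet} for $|a|<M$. The closest work on higher modes is \cite{AAGKerr}. It treats the projections $\ell=0$, $\ell=1$ and $\ell\ge2$ of scalar waves, and it states the scalar laws for general $(\ell,\ell')$ as an expectation. We know of no earlier proof for general modes, for any spin, when $a\ne0$.

We borrow several ideas. Representing the tail by an integral along a branch cut goes back to Leaver \cite{Leaver}. On Kerr, the first three orders of this integral for a fixed spheroidal mode were calculated in \cite{CKO,CKNO}. Monodromy was used for black hole scattering in \cite{Castro}, and the normal form in Lemma \ref{lem:normal} is of Poincar\'e--Dulac type. Time integrals, and their relation to Newman--Penrose constants, come from \cite{AAG18,AAGKerr}; see also \cite{GK}.

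Our proof joins the two approaches. The sum in \eqref{eq:tail} is an exact regular solution, and we show that its difference from $\psi$ has as many time integrals as we wish. The only global input is a weak form of Millet's decay estimate, Theorem \ref{thm:Millet} below.

\section{General conventions and basic estimates}

\subsection{Conventions}
Implicit constants may depend on the solution and on all fixed parameters, but not on $(\tau,r)$. For large $\tau$ we have $v\sim\tau+r$, hence
\begin{equation}\label{eq:rv}
\tau^{-1}\lesssim r/v\lesssim1 .
\end{equation}
``Holomorphic'' means holomorphic near $z=0$. A function is \emph{log-analytic} if it is a convergent power series in $z$ and $z\log z$. When $(j,m)$ is fixed we drop these indices and put $k_+=j+s$, $k_-=s-j-1$ and $d=r_+-r_-$. If $j=0$, terms containing a factor $m$ are read as zero.

From \eqref{eq:T} we have $P_2=b+a^2\sin^2\theta$ and
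\begin{align*}
P_0&=\Delta\pa_r^2+2\big[(1-s)\rho+a\pp\big]\pa_r+\mathbf S,\\
P_1&=2(r^2+a^2-\Delta h')\pa_r-\Delta h''-2\big[(1-s)\rho+a\pp\big]h'+2(1-2s)r+2a\pp-2ias\cos\theta .
\end{align*}
For large $r$, $P_1=-(2r^2+O(1))\pa_r-2r+O(1)$. Thus, with $y=1/r$,
\begin{equation}\label{eq:scri}
r\T r^{-1}=\big(X+O(y)\big)\pa_y+\mathcal T,\qquad X=\big(2+O(y)\big)\pa_\tau+\Delta y^4\pa_y-2ay^2\pp .
\end{equation}
Here each $O(y)$ is a smooth function of $y$, and $\mathcal T$ is a second order operator in $\pa_\tau$ and angular derivatives with smooth coefficients. So $r\T r^{-1}$ is a smooth wave operator on $0\le y\le 1/r_+$, and both boundaries are null and outflowing. The Cauchy problem is therefore well posed in $\E$, and also in $\E^k$ with a finite loss of derivatives.

\subsection{Spheroidal harmonics}
With the standard choice of phases,
\[
\cos\theta\,Y_{\ell m}=\beta_{\ell+1}Y_{\ell+1,m}+\alpha_\ell Y_{\ell m}+\beta_\ell Y_{\ell-1,m},\quad
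\alpha_\ell=\frac{-ms}{\ell(\ell+1)},\quad \beta_\ell=\sqrt{\frac{(\ell^2-m^2)(\ell^2-s^2)}{\ell^2(4\ell^2-1)}} .
\]
The last term is absent for the lowest $\ell$, and all the other $\beta_\ell$ are positive. For fixed $m$, the operator $A(z)$ is symmetric for the bilinear form in which the $Y_{\ell m}$ are orthonormal, and $A(0)$ has simple spectrum. Analytic perturbation theory \cite[Chapter VII]{Kato} gives $\lambda_{jm}$ and $S_{jm}$, the latter with values in $C^\infty$.

\begin{lemma}\label{lem:ang}
\begin{enumerate}
\item $c_{j\ell}(z)=O(z^{|j-\ell|})$ and $\lambda_{jm}'(0)=-2iams^2/(j(j+1))$.
\item For $\ell=j+n\ge j$ we have $\gamma_{j\ell}=(-ia)^n\beta_{j+1}\cdots\beta_\ell\,e_n$, where
\[
e_{-1}=0,\qquad e_0=1,\qquad n(n+2j+1)e_n=2se_{n-1}+e_{n-2}.
\]
If $as\neq0$, then $\gamma_{j\ell}$ is a positive multiple of $(-ias)^n$. If $s=0$ and $a\ne0$, then $\gamma_{j\ell}\ne0$ exactly for even $n$.
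\item The coefficient of $z^i$ in $f-\sum_{j\le J}\sum_mg_{jm}S_{jm}$ is supported on the modes $\ell>J-i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of $z^i$ in $A(z)$ changes $\ell$ by at most $i$. By induction, the coefficient of $z^i$ in $S_{jm}$ involves only modes with $|\ell-j|\le i$. First order perturbation theory gives $\lambda'_{jm}(0)=2ias\alpha_j$. This proves (1).

The terms of order $z^n$ in the $Y_{\ell m}$ component of the eigenvalue equation are
\[
n(n+2j+1)\gamma_{j\ell}=-2ias\beta_\ell\gamma_{j,\ell-1}-a^2\beta_\ell\beta_{\ell-1}\gamma_{j,\ell-2}.
\]
This is the recursion in (2). It implies $s^ne_n>0$ when $s\ne0$, and the claim for $s=0$.

Let $\mathsf P(z)$ be the spectral projection of $A(z)$ onto the $S_{jm}$ with $j\le J$. For $\ell\le J$, insert the Taylor series of $S_{\ell m}$ into $(1-\mathsf P)S_{\ell m}=0$. An induction on the order gives $(1-\mathsf P)Y_{\ell m}=O(z^{J+1-\ell})$. By symmetry, $((1-\mathsf P)f)_{\ell m}=O(z^{J+1-\ell})$, which is (3).
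\end{proof}

\subsection{Radial solutions regular at the horizon}
Put $w=w_0e^{2zr^*}$ and $\W(u_1,u_2)=\Delta w(u_1u_2'-u_1'u_2)$. Then
\begin{equation}\label{eq:green}
\pa_r\W(u_1,u_2)=w\big(u_1L(z)u_2-u_2L(z)u_1\big).
\end{equation}
Since $\Delta=\rho^2-d^2/4$,
\begin{equation}\label{eq:Lrho}
L(0)\rho^k=(k-k_+)(k-k_-)\rho^k+2iamk\rho^{k-1}-\tfrac{d^2}{4}k(k-1)\rho^{k-2}.
\end{equation}
So $L(0)$ annihilates a polynomial $p$ and a convergent Laurent series $q$ of the form
\begin{equation}\label{eq:pq}
p=\rho^{k_+}\Big(1+\frac{iam(j+s)}{j\rho}+\cdots\Big),\qquad q=\rho^{k_-}\Big(1+\frac{iam(j+1-s)}{(j+1)\rho}+\cdots\Big),
\end{equation}
and $\W(p,q)=-(2j+1)$.

\begin{lemma}\label{lem:hor}
For small $z$, the kernel of $L(z)$ on $C^\infty([r_+,\infty))$ is spanned by a holomorphic family $R(\cdot,z)$ with $R(\cdot,0)=p$. For every holomorphic $g(z)$ with values in this space, the equation $L(z)\hat u=g(z)$ has a holomorphic solution.

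Moreover $p(r_+)\ne0$, unless $am=0$ and $s$ is a positive integer. In that case $R(r_+,z)$ has a simple zero at $z=0$.
\end{lemma}

\begin{proof}
Let $\sigma=r-r_+$ and $\varpi(z)=-s+2((r_+^2+a^2)z+iam)/d$. Then
\[
L(z)\sigma^i=d\,i(i+\varpi)\sigma^{i-1}+\big((i-k_+)(i-k_-)+O(z)\big)\sigma^i+O(z)\sigma^{i+1}.
\]
Fix an integer $n>|s|+1$. The indicial roots $0$ and $-\varpi$ have real part less than $n$. By the theory of regular singular points, $L(z)$ maps $\sigma^{n+1}C^\infty$ bijectively onto $\sigma^nC^\infty$, with holomorphic inverse.

It remains to study the induced map $\mathbb C^{n+1}\to\mathbb C^n$ on Taylor coefficients $(u_0,\dots,u_n)$. At $z=0$ its $i$-th row is
\[
(i-k_+)(i-k_-)u_i+d(i+1)(i+1+\varpi(0))u_{i+1}.
\]
The second coefficient vanishes only if $am=0$ and $i+1=s$. Outside this case the matrix has rank $n$, and a non-zero kernel vector has $u_0\neq0$. In this case the first coefficient is non-zero for all $i<s$. The rank is again $n$, and a non-zero kernel vector has $u_0=\dots=u_{s-1}=0\ne u_s$. Maximal rank persists for small $z$, which gives the first two statements.

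In the exceptional case $u_i=O(z)$ for $i<s$. Row $s-1$ and $\varpi'(0)\ne0$ show that $u_{s-1}$ has a simple zero. The earlier rows then show the same for $u_{s-2},\dots,u_0$.
\end{proof}

For $g\in C_c^\infty([r_+,\infty))$ and $L(z)\hat u=g$, we define
\begin{equation}\label{eq:I}
\mathcal I(z)[g]=\W(R,\hat u)\quad\text{evaluated at large }r,\qquad \mathcal I=\mathcal I(0).
\end{equation}
This is independent of the choice of $\hat u$ and holomorphic in $z$. By \eqref{eq:green} it equals $\int wRg\,\di r$ when $g$ vanishes near $r_+$.

\subsection{The stationary equation for high modes}

\begin{lemma}\label{lem:static}
For every $k$ there are $J$ and $k'$ with the following property. If $F\in\E^{k'}$ is supported on the modes $\ell>J$, then $P_0u=F$ has a solution $u\in\E^k$ supported on the same modes.
\end{lemma}

\begin{proof}
On the mode $(\ell,m)$, $P_0$ is the operator $L(0)$ with $j=\ell$. Put $K=k+2$ and $n=K+2|s|$, and let $\ell>n+K+|s|$. By \eqref{eq:Lrho} we may subtract from $u$ a combination of $\rho^{-1},\dots,\rho^{-K}$, with coefficients polynomially bounded in $\ell$. This reduces us to a source with $F^{(i)}=O(\rho^{-K-1-i})$ for $i\le n$.

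Assume first that $F$ has compact support. By Lemma \ref{lem:hor} there is a smooth solution $u$ that is a multiple of $q$ for large $r$. The derivative $u_n=u^{(n)}$ satisfies
\[
\Delta u_n''+2\big[(1-s+n)\rho+iam\big]u_n'-\lambda_nu_n=F^{(n)},\qquad\lambda_n=(\ell+s-n)(\ell-s+n+1)\ge0 .
\]
Multiply by $\rho^\nu\overline{u_n'}$ with $\nu=2n+2K$, take real parts, and integrate. The term with $iam$ drops out, and so do the boundary terms at infinity. The term with $\lambda_n$ contributes a non-negative quantity. The coefficient of $|u_n'|^2$ is
\[
2(1-s+n)\rho^{\nu+1}-\tfrac12(\rho^\nu\Delta)'\ge(1-2s+n-K)\rho^{\nu+1}\ge\rho^{\nu+1}.
\]
Therefore
\[
\|\rho^{n+K+1/2}u^{(n+1)}\|_{L^2(\di r)}\le\|\rho^{n+K-1/2}F^{(n)}\|_{L^2(\di r)},
\]
uniformly in $(\ell,m)$. Integration from infinity bounds $\rho^{K+i}u^{(i)}$ for $i\le n$, and hence the $\E^k$ norm of $u$. Cutting off $F$ and passing to the limit removes the support assumption. All losses are polynomial in $\ell$, so the modes can be summed when $k'$ is large.
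\end{proof}

\section{Weak decay implies rapid decay of high time derivatives}

We use the following consequence of \cite[Theorem 1.1]{Millet}. That theorem gives the stronger bound $|(\tau\pa_\tau)^n\psi|\lesssim\tau^{-\alpha+}r^{s+|s|+}(r+\tau)^{-1-s-|s|}$, $0<\alpha<1$, under weaker decay assumptions on the data.

\begin{thm}[Millet]\label{thm:Millet}
Let $|a|<M$ and $s\in\frac12\mathbb Z$. There is a spacelike hypersurface $\widetilde\Sigma$, crossing $\Hor$ and equal to a Boyer--Lindquist slice for large $r$, such that for every $n$ there is $K$ with the following property. If the Cauchy data of a solution on $\widetilde\Sigma$, and their radial and angular derivatives up to order $K$, are $O(r^{-K})$, then $|\pa_\tau^n\psi|\lesssim\tau^{-n}r^{-1/2}$ for $r\ge r_+$ and large $\tau$.
\end{thm}

\begin{prop}\label{prop:rapid}
For every $k$ there are $N\geq2$ and $k'$ such that every solution with data in $\E^{k'}$ satisfies $\|\pa_\tau^N\psi\|_k=O(\tau^{-k})$.
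\end{prop}

\begin{proof}
\emph{Step 1: for every $n$ there is $K$ such that all regular solutions satisfy}
\begin{equation}\label{eq:step1}
|\pa_\tau^{K+n}\psi|\lesssim\tau^{-n}r^{-1/2}.
\end{equation}
Let $F=\T(\chi(\tau)\psi)$, where $\chi=0$ for $\tau\le1/4$ and $\chi=1$ for $\tau\ge3/4$. If $rF=y^iF_i+O(y^{i+1})$, then \eqref{eq:scri} gives
\[
r\Big[\pa_\tau F-\T\Big(\frac{y^{i+2}F_i}{2i+2}\Big)\Big]=O(y^{i+1}).
\]
After $K$ such steps, $\pa_\tau^KF=\T U+F'$ with $U,F'\in C_c^\infty((0,1);\E)$, and $F'$ is $O(r^{-K})$ with all its derivatives in $(\tau,r)$ and the angles. For $\tau\ge1$, the function $\pa_\tau^K\psi$ is thus the forward solution with source $F'$.

Translate $\widetilde\Sigma$ into $\{\tau<0\}$, and let $\tilde t\ge0$ label its future translates. Extend $F'$ slightly across $\Hor$ and split it into pieces supported where $r\sim2^i$. The backward solution for the $i$-th piece is supported where $\tau\le1$ and $\tilde t,r\lesssim2^i$. There $r\gtrsim1+\tilde t$. The first order coefficients of $\Sigma^{-1}\T$ and the deformation tensor of the unit normal are $O(r^{-1})$, and the potential is $O(r^{-2})$. The standard energy estimate and Gr\"onwall's inequality therefore lose only a factor $2^{Ci}$, where $C$ depends on the number of derivatives but not on $K$.

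For large $K$, the sum of the backward solutions consequently has data on $\widetilde\Sigma$ as required in Theorem \ref{thm:Millet}. The forward solution minus this sum solves the homogeneous equation and equals $\pa_\tau^K\psi$ for $\tau\ge1$. This proves \eqref{eq:step1}.

\emph{Step 2: for every $k$ there is $N_k$ such that $\|\psi\|_k\lesssim\tau^{N_k}$ for all regular solutions.}
Integrating \eqref{eq:step1} with $n=0$ in time gives $|\psi|\lesssim\tau^Kr^{-1/2}$. The operators $\pa_\tau$ and $A(\pa_\tau)$ preserve regular solutions and commute with radial derivatives. By elliptic regularity on $\mathbb S^2$, a bound for a radial derivative that holds for all regular solutions therefore extends to all its time and angular derivatives. We call the latter tangential.

Fix a large $r_1$ and consider $r\le r_1$, in ingoing coordinates. Differentiating \eqref{eq:T} expresses
\[
\big(\Delta\hat V+2(i+1-s)\rho\big)\pa_r^{i+1}\psi
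\]
through tangential derivatives of $\pa_r^{i'}\psi$, $i'\le i$. By \eqref{eq:b}, $\Delta\hat V\tau>0$, and $\Delta\hat Vr\ge0$. Backward integral curves of $\Delta\hat V$ thus stay in $r\le r_1$ and reach $\tau=0$. If $s\le1$, the zeroth order coefficient is non-negative, and integration gives polynomial bounds by induction on $i$.

For $s>1$ we use the Teukolsky--Starobinsky relation: $(\pa_r^{2s}\psi)(\pi-\theta)$ is a regular solution of spin $-s$. Indeed, when $\pa_r^i$ is commuted through \eqref{eq:T}, the coefficient of $\pa_v\pa_r^{i-1}\psi$ is $2i(i-2s)$. For $i=2s$ this vanishes, and the other terms form the operator of spin $-s$ after the reflection. The previous case bounds the radial derivatives of order at least $2s$, and interpolation in $r$ bounds the others.

For $r\ge r_1$, differentiating \eqref{eq:scri} expresses $(X+O(y))\pa_y^{i+1}(r\psi)$ through tangential derivatives of $\pa_y^{i'}(r\psi)$, $i'\le i$. Along backward integral curves of $X$, the radius increases at a rate comparable to $1$, so $\int y\,\di\tau\lesssim\log\tau$. By induction, $|\pa_y^i(r\psi)|\lesssim\tau^{C_i}y^{-1/2}$ for all $i$. One integration in $y$ removes the factor $y^{-1/2}$.

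\emph{Step 3.} Let $\Psi=r\pa_\tau^{K+n}\psi$. By Step 1, $\|\Psi\|_{L^1(\di y\,\di\omega)}\lesssim\tau^{-n}$. By Step 2, $\|\Psi\|_{C^{k+1}}\lesssim\tau^{N_{k+1}}$, with an exponent independent of $n$. The same bounds hold for the time derivatives of $\Psi$. The Gagliardo--Nirenberg inequality
\[
\|\Psi\|_{C^k}\lesssim\|\Psi\|_{L^1}^{\delta}\|\Psi\|_{C^{k+1}}^{1-\delta},\qquad\delta=\tfrac1{k+4},
\]
with $n$ large proves the claim for regular solutions. By the Banach--Steinhaus theorem on $\E\times\E$, the constant is bounded by an $\E^{k'}$ norm of the data. Density finishes the proof.
\end{proof}

\begin{lemma}\label{lem:timeint}
For every $k$ there are $N$ and $k'$ with the following property. If the source of a regular solution satisfies $f(z)=P(z)\sum_{i<N}z^iu_i+O(z^N)$ with $u_i\in\E^{k'}$, then $\|\psi\|_k=O(\tau^{-k})$.
\end{lemma}

\begin{proof}
Take $N$ from Proposition \ref{prop:rapid}, and put $\varphi_{-1-i}=-u_i$. By \eqref{eq:source}, the hypothesis says that
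\[
P_0\varphi_n+P_1\varphi_{n+1}+P_2\varphi_{n+2}=0\qquad(-N\le n\le-1).
\]
For $k'$ large, the $N$-th time derivative of the solution with data $(\varphi_{-N},\varphi_{1-N})$ therefore has data $(\varphi_0,\varphi_1)$, and so equals $\psi$. Now apply Proposition \ref{prop:rapid}.
\end{proof}

\section{The radial equation at low frequency}

Throughout this section $(j,m)$ is fixed.

\subsection{The outgoing solution and a normal form}
In the variable $x=2z\rho$,
\begin{align*}
L(z)={}&(x^2-d^2z^2)\pa_x^2+\big[2(1-s)x+x^2+4z(Mx+iam)+4z^2(M^2+a^2)\big]\pa_x\\
&+(1-2s)x+2z\big((1-2s)M+iam\big)-\lambda(z)\;=:\;L^\flat+zL_1^\flat+O(z^2).
\end{align*}
The point $x=\infty$ is an irregular singular point of rank one. By the classical theory \cite[Chapter 7]{Olver} there are solutions
\[
U\sim e^{-x}x^{-1-4Mz}\quad(|\arg x|\le\pi),\qquad \widetilde U\sim x^{2s-1}\quad(x\to-\infty).
\]
They are holomorphic in $z$ for fixed $x$, and they have complete, differentiable expansions in $1/x$ that are uniform in small $z$.

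We regard $U$ as a function of $r>r_+$ and of $z$ in a slit disc, with $\arg x=\arg z\in[-\pi,\pi]$. Its values at $z=\eta e^{\pm i\pi}$ are denoted by $U_\pm$. For large $r$, the function $e^{zh}U$ agrees with an element of $\E$.

The operator $L^\flat$ reduces to Kummer's. It has the two single-valued solutions
\begin{equation}\label{eq:flat}
U_0=(-1)^{j-s}x^{j+s}\pa_x^{j-s}\big(e^{-x}x^{-j-s-1}\big),\qquad x^{k_+}e^{-x}E(x),
\end{equation}
where $E(x)={}_1F_1(j+1+s;2j+2;x)$. The first is $U|_{z=0}$, and it behaves like $\frac{(2j)!}{(j+s)!}x^{k_-}$ as $x\to0$.

Let $\xi=1/\rho$, so that $z=x\xi/2$ and $\vartheta:=\rho\pa_\rho=x\pa_x-\xi\pa_\xi$. Write a solution of $L(z)u=0$ as $u=\mathbf y_1+\mathbf y_2$, with $\vartheta u=k_+\mathbf y_1+k_-\mathbf y_2$. The equation becomes
\begin{equation}\label{eq:system}
\vartheta\mathbf y=(\Lambda+B(\xi,x))\mathbf y,\qquad\Lambda=\operatorname{diag}(k_+,k_-),
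\end{equation}
where $B$ is holomorphic near $(0,0)$ and $B(0,0)=0$.

\begin{lemma}\label{lem:normal}
There are holomorphic matrices $G(\xi,x)$, $\mathbf N(z)$ and $\widetilde{\mathbf N}(z)=(2z)^{-\Lambda}\mathbf N(z)(2z)^\Lambda$, with $G(0,0)=I$ and $\mathbf N(0)=\widetilde{\mathbf N}(0)=0$, such that
\begin{equation}\label{eq:bases}
G\rho^\Lambda\rho^{\mathbf N}\qquad\text{and}\qquad Gx^\Lambda x^{\widetilde{\mathbf N}}=G\rho^\Lambda\rho^{\mathbf N}\,(2z)^\Lambda(2z)^{\widetilde{\mathbf N}}
\end{equation}
are fundamental matrices of \eqref{eq:system} on a polydisc $|\xi|\le\xi_0$, $|x|\le x_0$.
\end{lemma}

\begin{proof}
The substitution $\mathbf y=(I+H)\tilde{\mathbf y}$ turns $B$ into $C$ if
\[
\vartheta H-[\Lambda,H]=B+BH-HC-C .
\]
The operator $\mathcal D$ on the left multiplies each matrix monomial by an integer. Let $\Pi$ be the projection onto the monomials for which this integer is zero. We solve
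\[
C=\Pi(B+BH-HC),\qquad H=\mathcal D^{-1}(1-\Pi)(B+BH-HC)
\]
in the Banach algebra of absolutely convergent power series on a small polydisc that vanish at the origin. There $\Pi$ and $\mathcal D^{-1}(1-\Pi)$ are bounded by $1$ and $B$ is small, so the contraction principle applies.

Since $C=\Pi C$, its diagonal entries are functions of $z$. The entries $C_{12}$ and $C_{21}$ are functions of $z$ multiplied by $x^{2j+1}$ and $\xi^{2j+1}$ respectively. Hence $C=\rho^\Lambda\mathbf N\rho^{-\Lambda}=x^\Lambda\widetilde{\mathbf N}x^{-\Lambda}$, with $\mathbf N$ and $\widetilde{\mathbf N}$ holomorphic and nilpotent at $z=0$. This gives \eqref{eq:bases} with $G=I+H$.

On $\{x=0\}$ the equation is $L(0)u=0$, with monodromy $\exp(2\pi i\mathbf N(0))$. On $\{\xi=0\}$ it is $L^\flat u=0$, with monodromy $\exp(2\pi i\widetilde{\mathbf N}(0))$. Both monodromies are trivial, by \eqref{eq:pq} and \eqref{eq:flat}. So both nilpotent matrices vanish.
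\end{proof}

\subsection{The jump across the cut}

\begin{prop}\label{prop:jump}
For fixed $r>r_+$, the function $(2z)^{-k_-}U$ and its $r$-derivative are log-analytic, and $(2z)^{-k_-}U\to\frac{(2j)!}{(j+s)!}q$ as $z\to0$. The Wronskian $\W(R,U)$ has no zero in a small slit disc, and
\begin{equation}\label{eq:defD}
D(\eta):=-\frac1{2\pi i}\,\frac{\W(U_+,U_-)}{\W(R,U_+)\,\W(R,U_-)}
\end{equation}
has property (1) of Theorem \ref{thm:tail}.
\end{prop}

\begin{proof}
Let $\tilde{\mathbf c}(z)$ be the coefficient vector of $U$ in the second basis \eqref{eq:bases}. Evaluation at $x=x_0$ shows that it is holomorphic, and its second entry at $z=0$ is $(2j)!/(j+s)!$. In the first basis, $(2z)^{-k_-}U$ has the coefficient vector
\[
\operatorname{diag}\big((2z)^{2j+1},1\big)\,(2z)^{\widetilde{\mathbf N}}\,\tilde{\mathbf c}(z).
\]
This is log-analytic because $\widetilde{\mathbf N}(0)=0$, and its constant term is $(0,(2j)!/(j+s)!)$. At $z=0$ the second column of the first basis corresponds to $q$. This proves the first statement at $\rho=1/\xi_0$, and the equation propagates it to every $r>r_+$. In particular,
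\begin{equation}\label{eq:WRU}
\W(R,U)=-(2z)^{s-j-1}\frac{(2j+1)!}{(j+s)!}\,(1+\cdots),
\end{equation}
where $(1+\cdots)$ denotes a log-analytic function with constant term $1$.

Let $w^\flat=x^{-2s}e^x$ and $\W^\flat(u_1,u_2)=x^2w^\flat(u_1\pa_xu_2-u_2\pa_xu_1)$. Evaluating at $x=-x_0$ gives
\[
\W(U_+,U_-)=(2z)^{2s-1}\W^\flat(U_+,U_-)(1+\cdots),
\]
and $\W^\flat(U_+,U_-)$ is holomorphic in $z$. Expand $U=U_0+zU_1+O(z^2)$ at fixed $x$. The function $U_0$ is single-valued, and $\pa_x\W^\flat(U_0,U_1)=-w^\flat U_0L_1^\flat U_0$. Integration around $x=0$ yields
\begin{equation}\label{eq:Wflat}
\W^\flat(U_+,U_-)=2\pi iz\,\Res_{x=0}\big(w^\flat U_0L_1^\flat U_0\big)+O(z^2).
\end{equation}

Put $\Omega=w^\flat U_0^2$. With the value of $\lambda'(0)$ from Lemma \ref{lem:ang},
\[
w^\flat U_0L_1^\flat U_0=2M\big[(x\Omega)'-x\Omega\big]+2iam\Big[\Omega'+\frac{s}{j(j+1)}\Big(s+\frac{2j(j+1)}x\Big)\Omega\Big].
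\]
The last term has no residue. Indeed, $\mathsf y=x^{1-s}e^{x/2}U_0$ solves $\mathsf y''=\mathsf Q\mathsf y$ with $\mathsf Q=\frac14+\frac sx+\frac{j(j+1)}{x^2}$, and so
\[
\big(s+2j(j+1)/x\big)\Omega=-\mathsf Q'\mathsf y^2=\big((\mathsf y')^2-\mathsf Q\mathsf y^2\big)'
\]
is the derivative of a single-valued function.

It remains to compute $\Res(x\Omega)$. Write one factor $U_0$ as in \eqref{eq:flat}. What multiplies the derivative is, up to the sign $(-1)^{j-s}$, the monic polynomial $x^{j-s+1}e^xU_0$ of degree $j-s$. Integrating by parts $j-s$ times gives
\[
\Res(x\Omega)=(j-s)!\,\Res\big(e^{-x}x^{-j-s-1}\big)=(-1)^{j+s}\frac{(j-s)!}{(j+s)!}.
\]
The residue in \eqref{eq:Wflat} is $-2M$ times this number. Substituting into \eqref{eq:defD} and using \eqref{eq:WRU}, we find
\[
D=(-1)^{j+s}M\frac{(j-s)!\,(j+s)!}{((2j+1)!)^2}(2z)^{2j+2}(1+\cdots),\qquad z=-\eta .
\]
This is \eqref{eq:D}.
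\end{proof}

\subsection{A global estimate for the regular solution}

\begin{prop}\label{prop:global}
For small $\eta>0$, all $r\ge r_+$ and each $i\in\mathbb N$,
\begin{equation}\label{eq:global}
\big|(r\pa_r)^i\big[e^{-\eta h}R(r,-\eta)-p(r)E(-2\eta r)\big]\big|\lesssim\eta|\log\eta|\,r^{j+s}(1+\eta r)^{-j-s-1}.
\end{equation}
Moreover, $\eta^{j+s+1}\lim_{r\to\infty}re^{-\eta h}R(r,-\eta)$ is log-analytic.
\end{prop}

\begin{proof}
Let $z=-\eta$. For $\rho\le1/\xi_0$ the estimate follows from holomorphy in $z$.

Next let $1/\xi_0\le\rho\le x_0/(2\eta)$. The coefficient vector of $R$ in the first basis \eqref{eq:bases} is holomorphic, with first entry $1$ at $z=0$. Since $\mathbf N(0)=0$,
\[
R=\rho^{k_+}\mathcal F(\xi,x,z\log\rho)
\]
with $\mathcal F$ holomorphic. We have $\mathcal F(\xi,0,0)=\rho^{-k_+}p$. Also $x^{k_+}\mathcal F(0,x,0)$ solves $L^\flat u=0$ and $\mathcal F(0,0,0)=1$, so $\mathcal F(0,x,0)=e^{-x}E(x)$. The difference $\mathcal F(\xi,x,0)-\mathcal F(\xi,0,0)\mathcal F(0,x,0)$ vanishes on both axes, and is therefore $O(\xi x)=O(\eta)$. Finally, $e^{zh}=e^x(1+O(\eta\log\rho))$ and $\log\rho\lesssim|\log\eta|$. This proves \eqref{eq:global} in the second region.

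For $x\le-x_0$, write $(2z)^{k_+}R=\mu U_++\tilde\mu\widetilde U$. Matching at $x=-x_0$ shows that $\mu$ and $\tilde\mu$ are log-analytic, and that their constant terms represent $x^{k_+}e^{-x}E(x)$. By the expansions at infinity,
\[
e^{zh}U_+=(2z)^{-4Mz}e^{O(\eta)}x^{-1}\mathsf U(1/x,z),
\]
with $\mathsf U$ smooth up to $1/x=0$ and holomorphic in $z$. Hence $e^{zh}U_+=e^xU_0+O(\eta|\log\eta|/|x|)$. The same error bound holds for $e^{zh}\widetilde U$, because $\log\rho\le\log|x|+|\log\eta|$ and $e^x$ absorbs all powers of $|x|$. In this region $p=\rho^{k_+}(1+O(\eta))$ and $\eta^{-k_+}|x|^{-1}\sim r^{k_+}(\eta r)^{-k_+-1}$. This gives \eqref{eq:global}.

All these estimates are stable under $r\pa_r$. Only $\mu U_+$ contributes to the limit $r\to\infty$, which gives the last statement.
\end{proof}

\section{Time integrals imply the tail formula}

\subsection{Newman--Penrose constants and reduction to compact support}
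Fix $(j,m)$ and put $L^h(z)=e^{zh}L(z)e^{-zh}$, so that $P(z)(uS)=(L^h(z)u)S$ for radial $u$. Let $\chi(r)$ vanish near $r_+$ and equal $1$ for large $r$.

By \eqref{eq:green}, $\NP[L(0)u]=0$ for all radial $u\in\E$. Since $\pa_\tau(P_2\pa_\tau\psi+P_1\psi)=-P_0\psi$, the Newman--Penrose constants do not depend on the slice on which they are computed.

\begin{lemma}\label{lem:reduce}
Let $g(z)$ be holomorphic with values in the radial functions of $\E$, and let $N\in\mathbb N$. There are polynomials $u(z)$ and $\hat g(z)$, with coefficients in $\E$ and $C_c^\infty([r_+,\infty))$ respectively, such that
\begin{equation}\label{eq:reduce}
zg(z)=L^h(z)u(z)+\hat g(z)+O(z^{N+1}).
\end{equation}
Moreover, $u(0)$ is a multiple of $\chi q$ and $\mathcal I[\hat g(0)]=\NP[g(0)]/(2M)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Lrho}, $L(0)$ acts triangularly on formal series in $\rho^{-1},\rho^{-2},\dots$, and its only zero diagonal entry is at $\rho^{k_-}$. Since $\NP[\rho^{k_-}]=1$, its formal range is the kernel of $\NP$. A rapidly decaying error is removed by variation of constants, integrating from infinity. By Borel's lemma, $L(0)u=g_1$ is thus solvable in $\E$ modulo compactly supported functions whenever $\NP[g_1]=0$.

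We claim that
\begin{equation}\label{eq:transv}
\NP\big[\pa_zL^h(0)(\chi q)\big]=2M(2j+1).
\end{equation}
For large $r$ the argument equals $L'(0)q-L(0)(hq)$. From \eqref{eq:L} and \eqref{eq:pq},
\begin{align*}
L'(0)q&=\rho^{s-j}\Big[-2(j+s)+\rho^{-1}\Big(2iam-2iam\frac{(j+1)^2-s^2}{j+1}-2M(2j+1)-\lambda'(0)\Big)+\cdots\Big],\\
w_0p&=\rho^{j-s}\Big[1-\frac{iam(j-s)}{j\rho}+\cdots\Big].
\end{align*}
The coefficient of $\rho^{-1}$ in the product is
\[
-2M(2j+1)-\frac{2iams^2}{j(j+1)}-\lambda'(0)=-2M(2j+1).
\]
By \eqref{eq:green}, $w_0pL(0)(hq)$ is the derivative of $h\W(p,q)+\Delta w_0pqh'$. The only logarithm here is $4M\W(p,q)\log\rho$, so $-L(0)(hq)$ contributes $4M(2j+1)$. This proves \eqref{eq:transv}.

Now solve \eqref{eq:reduce} order by order, modulo compactly supported functions. Each $u_i$ is determined up to a multiple of $\chi q$. By \eqref{eq:transv} this multiple can be chosen so that the equation for $u_{i+1}$ is solvable. In particular $u_0=t_0\chi q$ with $t_0=\NP[g(0)]/(2M(2j+1))$. Then $\hat g(0)=-t_0L(0)(\chi q)$, and $\mathcal I[\hat g(0)]=-t_0\W(p,q)=\NP[g(0)]/(2M)$.
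\end{proof}

\subsection{Closing the proof of Theorem \ref{thm:tail}}
Given $k$, take $N$ and $k'$ from Lemma \ref{lem:timeint}. The number $J$ is fixed in Step 2, and $\veps$ is small depending on $J$.

\emph{Step 1: one spheroidal mode.} Let $j\le J$. In class $1$ put $u=0$ and $\hat g=zg_{jm}$. In class $0$, divide $g_{jm}$ by the highest possible power of $z$, apply Lemma \ref{lem:reduce}, and multiply back. (If $g_{jm}\equiv0$, take $u=\hat g=0$.) In both cases \eqref{eq:reduce} holds for $g=g_{jm}$, and
\[
\A(z):=z^{-1}\,\mathcal I(z)\big[e^{-zh}\hat g(z)\big]
\]
satisfies \eqref{eq:amp}.

Let $\hat u(z)$ be a holomorphic solution of $L(z)\hat u=e^{-zh}\hat g$, as in Lemma \ref{lem:hor}. On the slit disc define
\[
\Phi_{jm}(z)=\frac1z\Big[u+e^{zh}\Big(\hat u-\frac{\W(\hat u,U)}{\W(R,U)}R\Big)\Big]S_{jm}(z),
\]
with the Wronskians evaluated at large $r$. For large $r$ the inner bracket is a multiple of $U$, so $\Phi_{jm}$ takes values in $\E$. The function $P(z)\Phi_{jm}=z^{-1}(L^hu+\hat g)S_{jm}$ is holomorphic on the whole disc, and it equals $g_{jm}S_{jm}+O(z^N)$.

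At $z=0$, the function $\hat u(0)+u(0)$ is a multiple of $p$, and $\W(u(0),q)=0$. By Proposition \ref{prop:jump}, the square bracket therefore tends to zero, and $\Phi_{jm}=O(|\log z|)$ at fixed $r$. The identity
\[
\W(\hat u,U_+)\W(R,U_-)-\W(\hat u,U_-)\W(R,U_+)=\W(\hat u,R)\,\W(U_+,U_-)
\]
gives the jump across the cut:
\[
\Phi_{jm}(\eta e^{-i\pi})-\Phi_{jm}(\eta e^{i\pi})=2\pi i\,D(\eta)\A(-\eta)\,e^{-\eta h}R(r,-\eta)S_{jm}(-\eta).
\]

\emph{Step 2: the remainder.} Let $\Phi=\sum_{j\le J}\sum_m\Phi_{jm}$ and $\tilde f=P(z)\Phi$. Let $\Gamma$ be the circle $|z|=\veps$, traversed from $\arg z=-\pi$ to $\arg z=\pi$, and put
\[
\tilde\psi=\frac1{2\pi i}\int_\Gamma e^{z\tau}\Phi(z)\,\di z .
\]
Since $\tilde f$ is holomorphic on the disc, $\T\tilde\psi=0$, and $\tilde\psi$ is a regular solution. Collapsing $\Gamma$ onto the cut at fixed $r$ shows that $\tilde\psi$ is the sum of integrals in \eqref{eq:tail}. By \eqref{eq:source}, its source for $|z|<\veps$ is
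\[
\frac1{2\pi i}\int_\Gamma\frac{P(z')-P(z)}{z'-z}\,\Phi(z')\,\di z'=\tilde f(z)-P(z)\,\frac1{2\pi i}\int_\Gamma\frac{\Phi(z')}{z'-z}\,\di z' .
\]
The last integral is holomorphic with values in $\E$. Hence, modulo $O(z^N)$ and $P(z)$ applied to a polynomial with coefficients in $\E$, the source of $\psi-\tilde\psi$ is
\[
f-\sum_{j\le J}\sum_mg_{jm}S_{jm}=:\sum_iz^iF_i .
\]
By Lemma \ref{lem:ang}, the coefficients $F_i\in\E$ with $i<N$ are supported on $\ell>J-N$. The operators $P_1$ and $P_2$ change $\ell$ by at most $2$. If $J$ is large, $N$ applications of Lemma \ref{lem:static} therefore solve
\[
P_0u_i=F_i-P_1u_{i-1}-P_2u_{i-2}\quad(0\le i<N),\qquad u_{-1}=u_{-2}=0,
\]
with $u_i\in\E^{k'}$. Lemma \ref{lem:timeint} now gives \eqref{eq:tail}.

\emph{Step 3: expansions.} At fixed $r$, the integrand in \eqref{eq:tail} is $e^{-\eta\tau}$ times a convergent power series in $\eta$ and $\eta\log\eta$. By Proposition \ref{prop:global} the same holds on $\Scri$ after multiplication by $r$. Watson's lemma gives the expansions, since $k$ is arbitrary. \qed

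\section{Price's law for all modes}

\subsection{The contribution of one spheroidal mode}
Put $\mathfrak m_j=(r/v)^{j+s}v^{-1}\tau^{-j-1+s}$.

\begin{prop}\label{prop:one}
Let $e\in\mathbb N$, and let $\mathcal B(z)=\mathcal B_0z^{e-1}+O(z^e)$ be meromorphic on the closed disc $|z|\le\veps$ with no pole except possibly at $0$. For large $\tau$, the integral $\mathcal J=\int_0^\veps e^{-\eta v}D(\eta)\mathcal B(-\eta)R(r,-\eta)\,\di\eta$ satisfies
\begin{gather*}
|(r\pa_r)^i\pa_\tau^n\mathcal J|\lesssim\mathfrak m_j\tau^{-e-n},\\
\big|\mathcal J-C_j\mathcal B_0\,p(r)\,\pa_\tau^e(\tau^{-j-1+s}v^{-j-1-s})\big|\lesssim\mathfrak m_j\tau^{-e-1}\log\tau .
\end{gather*}
\end{prop}

\begin{proof}
We have $|(x\pa_x)^iE(x)|\lesssim(1+|x|)^{-j-1-s}$ for $x\le0$. Treating $r\le\tau$ and $r\ge\tau$ separately gives
\[
\int_0^\infty e^{-\eta\tau}\eta^{2j+1+e}\,r^{j+s}(1+\eta r)^{-j-s-1}\,\di\eta\lesssim\mathfrak m_j\tau^{-e}.
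\]
An additional factor $\eta|\log\eta|$ in the integrand gains $\tau^{-1}\log\tau$. By \eqref{eq:D} and \eqref{eq:global}, this proves the first bound. It also reduces the second to the Laplace transform
\[
\int_0^\infty e^{-\eta\tau}\eta^{2j+1}E(-2\eta r)\,\di\eta=(2j+1)!\;\tau^{-j-1+s}(\tau+2r)^{-j-1-s}
\]
and its time derivatives. Replacing $\tau+2r$ by $v$ causes a relative error $O(\log(2+r)/(\tau+r))$, which is $O(\tau^{-1}\log\tau)$.
\end{proof}

\subsection{Coupling of the data}
Let the data be $\varphi_i(r)Y_{\ell'm}$, and write $\langle P_i\rangle u=(P_i(uY_{\ell'm}))_{\ell'm}$. By \eqref{eq:b}, $\langle P_2\rangle$ is a negative function with a non-zero limit at infinity.

\begin{lemma}\label{lem:coupling}
We have $g_{jm}=B^0(z)\varphi_0+B^1(z)\varphi_1$. With $n=\ell'-j$, the radial operators $B^0$ and $B^1$ are as follows, up to higher powers of $z$:
\[
\begin{array}{c|c|c}
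&B^0&B^1\\\hline
n\ge2&n(n+2j+1)\gamma_{j\ell'}\,z^{n-1}&-a^2\beta_{\ell'}\beta_{\ell'-1}\gamma_{j,\ell'-2}\,z^{n-2}\\
n=1&(2j+2)\gamma_{j\ell'}&-a^2\beta_{\ell'}(\alpha_j+\alpha_{\ell'})\\
n=0&\langle P_1\rangle&\langle P_2\rangle\\
n=-1&-2ias\beta_j&\text{a constant}\\
n\le-2&0&\text{a constant}
\end{array}
\]
If $m=0$ and $j=|s|=\ell'-1$, then $B^1=z\gamma_{j\ell'}\langle P_2\rangle+O(z^2)$.
\end{lemma}

\begin{proof}
We have $B^1=\sum_\ell c_{j\ell}(z)(P_2Y_{\ell'm})_{\ell m}$ and $P_2=b+a^2-a^2\cos^2\theta$. Lemma \ref{lem:ang} gives the second column. In the last case of the statement, the term $\ell=j$ vanishes and there is no mode $\ell=j-1$, so only $\ell=\ell'$ contributes at order $z$.

The operator $P_1+zP_2$ is a radial operator plus $(A(z)-A(0))/z$. The radial part contributes $O(c_{j\ell'})$ to $B^0$. By the symmetry of $A(z)$, the angular part contributes $z^{-1}(\lambda_{\ell'm}(0)-\lambda_{jm}(z))c_{j\ell'}(z)$. This gives the first column for $n\ge1$. For $n\le0$, evaluate at $z=0$.
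\end{proof}

If $s=0$, then $g_{jm}\equiv0$ for odd $n$. In all cases, $g_{jm}=O(z^{n_j})$ for each type in \eqref{eq:lstar}. For general data supported on modes $\ell''\ge\ell'$, the same follows from $c_{j\ell}=O(z^{|j-\ell|})$, since $f$ is supported on $\ell\ge\ell'-2$.

\subsection{Closing the proof of Theorem \ref{thm:price}}
Project \eqref{eq:tail} onto $Y_{\ell m}$, with $k$ and $J$ large. By \eqref{eq:rv} the remainder is negligible. Apply Proposition \ref{prop:one} to $\mathcal B=\A_{jm}c_{j\ell}$, with $e=|\ell-j|+n_j+\iota$.

For $j\le\ell$ we have $\mathcal B_0=\gamma_{j\ell}Q_j$, and
\[
\mathfrak m_j\tau^{-e}=(r/v)^{j+s}v^{-1}\tau^{-\ell-1+s-\iota-n_j}.
\]
By \eqref{eq:rv}, this is $O(\mathfrak B)$, and it equals $\mathfrak B$ for $j=\min(\ell,\ell_*)$. For $j>\ell$ we use $\mathfrak m_j\lesssim\tau^{\ell-j}\mathfrak m_\ell$ and $n_j\ge n_\ell-(j-\ell)$, which give $\mathfrak m_j\tau^{-e}\lesssim\tau^{-1}\mathfrak B$. This proves \eqref{eq:price}.

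If $\zeta=1$, then by Lemma \ref{lem:hor} each integrand in \eqref{eq:tail} has at $r=r_+$ an additional factor $\eta$, with non-zero coefficient. Each term then decays exactly one power faster.

It follows that the three limits exist and have the form
\[
\sum_{j\in\mathsf J}\epsilon_j\gamma_{j\ell}Q_j,\qquad\epsilon_j\ne0 .
\]
In (1) we exclude the zeros of the $p_{jm}$, $j\le\ell$. In (1) and (2), $\mathsf J=\{j\le\min(\ell,\ell_*)\}$, and in (3), $\mathsf J=\{\min(\ell,\ell_*)\le j\le\ell\}$. If $s=0$, we keep only the $j$ with $\ell-j$ even. By Lemma \ref{lem:ang}, all the remaining $\gamma_{j\ell}$ are non-zero.

To show that the limits do not vanish identically, take data supported in large $r$. Then $Q_j$ is the sum of the pairings of $\varphi_0$ and $\varphi_1$ with kernels $K_j^0$ and $K_j^1$. These arise by applying to $w_0p_{jm}$ the transposed coefficients of $z^{n_j}$ in Lemma \ref{lem:coupling}. The pairing is the integral in class $1$, and $(2M)^{-1}$ times the coefficient of $\rho^{-1}$ in class $0$. In either class, a kernel with leading term $c\rho^i$, where $c\ne0$ and $i\in\mathbb N$, gives a non-zero functional.

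\emph{Data with $\varphi_0=0$.} Each $K_j^1$ either vanishes or has exact order $\rho^{j-s}$. Lemma \ref{lem:coupling} and the definition of $\ell_*$ show that it does not vanish for $j\le\ell_*$; note that $\alpha_j+\alpha_{j+1}\neq0$ when $ms\ne0$. The set $\mathsf J$ contains such an index. The largest $j\in\mathsf J$ with $K_j^1\ne0$ then dominates the total kernel.

\emph{Data with $\varphi_1=0$.} For $j<\ell'$ the kernel $K_j^0$ has exact order $\rho^{j-s}$, and for $j>\ell'+1$ it vanishes. Since $\langle P_1\rangle=-2r^2\pa_r-2r+\cdots$,
\[
K_{\ell'}^0\sim2(\ell'+1-s)\rho^{\ell'+1-s},\qquad K_{\ell'+1}^0\sim-2ias\beta_{\ell'+1}\rho^{\ell'+1-s}.
\]
The set $\mathsf J$ contains some $j\le\ell'$. So a cancellation could occur only between these two kernels, which requires case (3), $s\ne0$ and $\ell>\ell'$. There
\[
\epsilon_j=(-1)^{\ell-j+\iota}\,2^{-j-1-s}\,\frac{(\ell+\iota-s)!}{(j-s)!}\,C_j
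\]
has a sign independent of $j$. By Lemma \ref{lem:ang}, both $\gamma_{\ell'\ell}$ and $-ias\gamma_{\ell'+1,\ell}$ are positive multiples of $(-ias)^{\ell-\ell'}$. The two contributions therefore add.

\emph{General data.} The value of $\ell_*$ always agrees with that of one of the two special types, so this case follows from them. \qed

\section{Decay for the full Maxwell field}

In this section we prove Theorem \ref{thm:Maxwell}.

\subsection{Spin $\pm1$ components}
The support assumption gives $g_{jm}=O(z^{n_j})$ with $n_j=\max(\ell_*-j,0)$. By Theorem \ref{thm:tail}, Proposition \ref{prop:one} and \eqref{eq:rv}, for $s=\pm1$,
\begin{equation}\label{eq:extreme}
|(r\pa_r)^i\pa_\tau^n\psi_s|\lesssim\sum_{j\le J}\mathfrak m_j\tau^{-n_j-\iota-n}\lesssim(r/v)^{1+s}v^{-1}\tau^{-\ell_*-1-\iota+s-n}.
\end{equation}
The same holds for angular derivatives. This is the first bound in \eqref{eq:Maxdecay}.

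Suppose that $a=0$ and the Newman--Penrose constants with $j=\ell'$ vanish. Then $\A_{jm}=0$ for $j<\ell'$, and $\A_{\ell'm}$ has no pole. For $j>\ell'$ we have $\mathfrak m_j\lesssim\tau^{-1}\mathfrak m_{\ell'}$. So \eqref{eq:extreme} holds with $\iota=1$.

\subsection{The middle component}
As in \cite{Ma}, we recover $\psi_0$ from the charge and the angular equation. The flux of the self-dual part of $\mathbf F$ through a coordinate sphere does not depend on the sphere. In components it is
\[
\mathbf q=\frac1{4\pi}\int_{\mathbb S^2}\Big[\frac{r^2+a^2}{\kappa^2}\psi_0+\frac{a\sin\theta}{\kappa}\big(c_+\psi_{+1}+c_-\Delta\psi_{-1}\big)\Big],
\]
with numerical constants $c_\pm$ whose values play no role. The weight $(r^2+a^2)\kappa^{-2}$ is bounded and has mean $1$. So the weighted mean of $\Theta=\psi_0-\mathbf q$ is bounded by $\sup_{\mathbb S^2}(r^{-1}|\psi_{+1}|+r|\psi_{-1}|)$. The first equation in \eqref{eq:Maxwell} is
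\[
\big(\pa_\theta+\tfrac i{\sin\theta}\pp\big)\Theta=2(\psi_{+1}+\kappa Y\psi_{+1})-ia\sin\theta\,\pa_\tau\Theta .
\]
The operator on the left is elliptic on $\mathbb S^2$, and its kernel consists of the constants. In hyperboloidal coordinates $Y=-\pa_r+h'\pa_\tau$. Hence \eqref{eq:extreme} and \eqref{eq:rv} give, uniformly in $r$,
\begin{equation}\label{eq:middle}
\|\pa_\tau^n\Theta\|_{H^2(\mathbb S^2)}\lesssim(r/v)^2\tau^{-\ell_*-1-\iota-n}+\|\pa_\tau^{n+1}\Theta\|_{H^2(\mathbb S^2)} .
\end{equation}
Moreover,
\[
2\Sigma\pa_\tau=\Delta\hat V+\Delta Y+ia\sin\theta\,(\mathcal L_0^+-\mathcal L_0^-).
\]
So \eqref{eq:Maxwell} bounds $\|\pa_\tau^{N+1}\Theta\|_{H^2(\mathbb S^2)}$ by the norms $\|\pa_\tau^N\psi_{\pm1}\|_3$. By Proposition \ref{prop:rapid}, these decay faster than any given power of $\tau$ when $N$ is large. Iterating \eqref{eq:middle} and applying Sobolev embedding proves the second bound in \eqref{eq:Maxdecay}.

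\subsection{Closing the proof of Theorem \ref{thm:Maxwell}}
It remains to construct Maxwell fields with the exact rates. We use a Debye potential \cite{CK}. Let $\Xi$ be a regular solution of spin $+1$, and put $\check\Xi(\theta)=\Xi(\pi-\theta)$. Substitution shows that
\[
\psi_{+1}=\mathcal L_0^+\mathcal L_1^+\check\Xi,\qquad
\psi_0=2(\kappa Y+1)\mathcal L_1^+\check\Xi-2ia\sin\theta\,Y\check\Xi,\qquad
\psi_{-1}=Y^2\check\Xi
\]
solve \eqref{eq:Maxwell}. The data of $\psi_{\pm1}$ are of the same class as those of $\Xi$.

Let $\ell_0=\max(|m|,1)$, and choose the data of $\Xi$ in the mode $(\ell_0,m)$ with $Q_{\ell_0}\ne0$. By Theorem \ref{thm:tail}, on bounded intervals of $r$ and with all derivatives, the leading term of $\Xi$ is a non-zero multiple of $p_{\ell_0m}Y_{\ell_0m}\tau^{-2\ell_0-2-\iota}$. The operator $\mathcal L_0^+\mathcal L_1^+$ with $\pa_v=0$ is injective on scalars of spin weight $-1$, and $p_{\ell_0m}''\ne0$. So the modes $(\ell_0,m)$ of both $\psi_{+1}$ and $\psi_{-1}$ decay exactly like $\tau^{-2\ell_0-2-\iota}$.

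Now apply the last statement of Theorem \ref{thm:price} to $\psi_{\pm1}$, with $\ell'=\ell_*=\ell_0$. It shows that $Q_{\ell_0}\ne0$ for both components. For every $\ell$, the limits (1) and (2) involve only $j=\ell_0$, and $\gamma_{\ell_0\ell}\ne0$. These limits are therefore non-zero. \qed

\end{document}
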